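\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem*{main-theorem}{Main theorem}
\newtheorem*{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Periodic orbits of continuum-wise expansive attractors}
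\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every continuum-wise expansive attractor of a homeomorphism of a compact manifold contains a periodic orbit. Unless the attractor is finite, it has exponentially many periodic orbits, and their closure contains a non-trivial continuum. The dimension is arbitrary, and no smoothness, shadowing or local product structure is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Expansivity as a source of periodic orbits}

A hyperbolic attractor has periodic orbits for two reasons. Its periodic pseudo-orbits are shadowed by true orbits, and the shadowing orbit is unique, hence periodic. We will see that periodic orbits are still forced when the first property is dropped and the second one is only kept in a weak form.

\paragraph{a- Expansive homeomorphisms.}
A homeomorphism is \emph{expansive} if any two distinct orbits move a definite distance apart at some time. Hiraide~\cite{H} and Lewowicz~\cite{L} showed that on a closed surface such a map is conjugate to an Anosov or a pseudo-Anosov map. In dimension three, Vieitez~\cite{V} classified the smooth expansive diffeomorphisms without wandering points. In higher dimensions, the structure theorem of~\cite{ABP} takes a dense set of periodic points as a hypothesis. The survey~\cite{P} asks whether an expansive homeomorphism of a manifold must have a periodic point at all.

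\paragraph{b- Separating continua instead of points.}
Kato~\cite{K1} introduced a wider class. Recall that a \emph{continuum} is a non-empty compact connected set. It is \emph{non-trivial} if it is not a point.

\begin{definition*}
A compact invariant set $\Lambda$ of a homeomorphism $f$ is \emph{continuum-wise expansive} (\emph{cw-expansive}) if there is $c>0$ such that every non-trivial continuum $A\subset\Lambda$ has an iterate $f^n(A)$, $n\in\ZZ$, of diameter larger than $c$.
\end{definition*}

A whole Cantor set of orbits may now stay together forever. This already happens for the map of $S^2$ obtained as the quotient of a hyperbolic automorphism of $\TT^2$ by $x\mapsto -x$ (see~\cite{A}). The class also contains the $N$-expansive homeomorphisms of~\cite{Mo}.

Extending work of Ma\~n\'e~\cite{Ma}, Kato proved that a cw-expansive set of positive dimension contains stable or unstable continua and has positive entropy; see also~\cite{RH}. Entropy alone does not produce periodic points for homeomorphisms, even on $\TT^2$, as an example of Rees~\cite{Re} shows. The closest result on periodic points that we know is due to Carvalho and Rego~\cite{CR}. They obtain density of periodic points in the non-wandering set under two further assumptions: the local product structure of~\cite{ACCV}, and a continuity property of its holonomies. This leaves the following problem.

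\begin{problem}
Does a cw-expansive homeomorphism of a compact manifold have a periodic point? Is it enough for the homeomorphism to be cw-expansive on an attractor?
\end{problem}

\paragraph{c- Main result.}
The answer to both questions is yes. We work on a compact \emph{Euclidean neighborhood retract} (ENR), that is, a compact set $X\subset\RR^d$ which is a retract of one of its neighborhoods. Compact topological manifolds, with or without boundary, and compact polyhedra are ENRs.

An \emph{attractor} is a set $\Lambda=\bigcap_{n\geq0}f^n(U)$, where $U$ is open, non-empty and satisfies $f(\overline U)\subset U$. Transitivity is not required, so $X$ itself is an attractor. A continuum $A$ is \emph{unstable} if $\diam f^{-n}(A)\to0$ as $n\to+\infty$.

\begin{main-theorem}
Let $f$ be a homeomorphism of a compact ENR and let $\Lambda$ be an infinite cw-expansive attractor of $f$. Then:
\begin{enumerate}
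\item there is $N\geq1$ such that, for every $k\geq1$, the map $f^{Nk}$ has at least $2^k$ fixed points in $\Lambda$;
\item the closure of the set of periodic points of $\Lambda$ contains a non-trivial unstable continuum.
\end{enumerate}
\end{main-theorem}

A finite attractor consists of periodic orbits, so every cw-expansive attractor contains one. Note that $\Lambda$ need not be locally connected, and that no expansivity is assumed outside $\Lambda$. The question in~\cite{P} corresponds to the special case where $\Lambda=X$ and $f$ is expansive.

\paragraph{d- Consequences.}
The closure of the set of periodic points is invariant, so the second item gives at once a criterion for density. It applies for instance to the continuum-wise fully expansive systems of~\cite{K2}.

\begin{corollary}
Let $\Lambda$ be as in the main theorem. If the iterates of each non-trivial unstable continuum of $\Lambda$ have a dense union in $\Lambda$, then the periodic points are dense in $\Lambda$.
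\end{corollary}

Since the theorem covers attractors, it also applies to non-invertible maps. The \emph{natural extension} of a map $g$ is the shift on the space of its full orbits.

\begin{corollary}\label{c.maps}
Let $g$ be a continuous self-map of a compact ENR whose natural extension is infinite and cw-expansive. Then there is $N\geq 1$ such that $g^{Nk}$ has at least $2^k$ fixed points for every $k\geq1$.
\end{corollary}

\subsection{Steps of the proof}

\paragraph{a- Finitely many models.}
Let $u$ be the largest cohomological dimension of a local unstable set. Such sets can be wild, and their cohomology is in general infinite-dimensional. We prove that, after iteration, every class of degree $u$ on a local unstable set becomes a sum of small classes taken from a fixed finite list (theorem~\ref{t.models}).

\paragraph{b- Two loops.}
Applying this to the classes of the list themselves gives a finite graph whose edges carry linear maps. Because $X$ is an ENR, the composition of two consecutive maps has finite rank. Over a finite field, the pigeonhole principle then provides two disjoint loops which fix a common non-zero linear form (theorem~\ref{t.loops}).

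\paragraph{c- Closing.}
The orbits which follow a given loop form a totally disconnected set $\Gamma$. If $\Lambda$ is expansive, $\Gamma$ has at most one point and is automatically periodic. In our setting $\Gamma$ could be an aperiodic Cantor set. The Lefschetz formula does not exclude this, since the contribution of degree $u$ might cancel with other degrees. We use total disconnectedness to detect a periodic point from a single degree (theorem~\ref{t.closing}).

\paragraph{Organization.}
Section~\ref{s.blocks} sets up the language, states these three theorems and derives the main theorem and corollary~\ref{c.maps}. The three theorems are proved in sections~\ref{s.models}, \ref{s.loops} and~\ref{s.closing}.

\subsection{Remarks on the hypotheses and on the tools}

\paragraph{\rm\em 1- The hypotheses.}
None of them can be removed. The minimal set of a Denjoy homeomorphism is cw-expansive and aperiodic, but it is not an attractor. An infinite minimal subshift is an expansive attractor in itself, but it is not an ENR. The product of an Anosov diffeomorphism with an irrational rotation has no periodic point, although the points which stay close to a given orbit only form an arc.

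\paragraph{\rm\em 2- Origin of the tools.}
The lemmas of section~\ref{ss.unstable} follow arguments of Ma\~n\'e~\cite{Ma} and Kato~\cite{K1}. Our blocks and transfer maps are a variant of the index pairs and index maps of discrete Conley theory~\cite{RS,Mr}, where finiteness properties on ENRs are classical. Splitting an index map along disjoint pieces appears in Szymczak~\cite{Sz} and, for zero-dimensional basic sets, in Bowen and Franks~\cite{BF}. We prove everything that we need from these sources. Corollary~\ref{c.maps} uses the construction of attractors by Barge and Martin~\cite{BM}.

\section{Blocks, links and periodic orbits}\label{s.blocks}

From now on $X\subset\RR^d$ is a compact ENR with the Euclidean distance, $f$ is a homeomorphism of $X$, and $\Lambda=\bigcap_{n\geq 0} f^n(U)$ is an infinite attractor which is cw-expansive with constant $c$. Any point whose backward orbit stays in $U$ belongs to $\Lambda$. We fix $\eps>0$ such that $8\eps\leq c$ and the closed $4\eps$-neighborhood of $\Lambda$ in $X$ is contained in $U$.

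\medskip
We write $H^q_c$ for \v Cech cohomology with compact supports and coefficients in $\ZZ/2$. For $F$ compact and $V$ open, $H^q_c(F\cap V)=\check H^q(F,F\setminus V)$. We use the following standard facts about locally compact subsets of Euclidean spaces (see~\cite[chapter II]{Bre} and~\cite[chapters IX, X]{ES}).
\begin{itemize}
\item[(C1)] Classes can be pulled back by proper maps, in particular restricted to closed subsets. They can be extended by zero from open subsets. These two operations commute. For $D$ closed in $Y$ there is a natural exact sequence
$$H^q_c(Y\setminus D)\to H^q_c(Y)\to H^q_c(D)\to H^{q+1}_c(Y\setminus D).$$
\item[(C2)] If compact sets $F_i$ decrease to $F$, then $H^q_c(F\cap V)=\varinjlim H^q_c(F_i\cap V)$. Every class of $H^q_c(F\cap V)$ is extended from some $F\cap V'$, with $V'$ open and $\overline{V'}\subset V$.
\item[(C3)] Let $\alpha\in\check H^q(F,F_0)$. For every finite open cover of $F$ of small enough mesh, $\alpha$ is the pull-back of a class of $H^q(\cN,\cN_0)$ by any map $F\to \cN$ given by a subordinate partition of unity. Here $\cN$ is the nerve of the cover and $\cN_0$ is the nerve of its trace on $F_0$.
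\item[(C4)] For $Y\subset\RR^d$, one has $H^q_c(Y)=0$ if $q>d$, and also if $q\geq1$ and $Y$ is totally disconnected.
\end{itemize}

\subsection{Unstable sets}\label{ss.unstable}

A continuum $A$ is joined to any of its points $x$ by a path of subcontinua containing $x$ which is continuous for the Hausdorff distance~\cite{N}. So if $\max_{0\leq k\leq n}\diam f^k(A)\geq\eps$, then $A$ has a subcontinuum containing $x$ for which this maximum is exactly $\eps$.

\begin{lemma}\label{l.kato}
The following properties hold for continua $A\subset\Lambda$.
\begin{enumerate}
\item For each $\eta>0$ there is $m(\eta)$ such that, if $\diam f^k(A)\leq c$ for all $|k|\leq m(\eta)$, then $\diam A<\eta$.
\item There is $\delta>0$ such that, if $A$ and $f^n(A)$ have diameter at most $\delta$, then $\diam f^k(A)<\eps$ for all $0\leq k\leq n$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the first item failed, a Hausdorff limit would be a non-trivial continuum with all its iterates of diameter at most $c$.

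For the second item, let $m=m(\eps)$. Choose $\delta$ so that any set of diameter at most $\delta$ has diameter less than $\eps$ under each $f^k$ with $|k|\leq m$. If the conclusion fails, take a subcontinuum $A'\subset A$ with $\max_{0\leq k\leq n}\diam f^k(A')=\eps$. The maximum is attained at a time $k$ with $m<k<n-m$. The first item applied to $f^k(A')$ gives a contradiction.
\end{proof}

Let $\cK$ be the family of non-empty compact sets $C\subset\Lambda$ such that $\diam f^{-k}(C)\leq c$ for all $k\geq0$. It is compact for the Hausdorff topology, and it contains the non-empty compact subsets of its elements. By lemma~\ref{l.kato}, each continuum in $\cK$ is unstable.

\begin{lemma}\label{l.continuum}
The family $\cK$ contains a non-trivial continuum.
\end{lemma}
\begin{proof}
Assume that it does not. Consider continua $A_j\subset X$ which meet $\Lambda$, and times $k_j\to\infty$, such that $\diam f^k(A_j)\leq\eps$ for $0\leq k\leq k_j$. If $A$ is a limit of the sets $f^{k_j}(A_j)$, its backward iterates meet $\Lambda$ and have diameter at most $\eps$. They lie in $U$, so $A\in\cK$. Hence every such limit is a point.

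It follows that any small enough continuum which meets $\Lambda$ has all its forward iterates of diameter less than $\eps$. Indeed, otherwise we could pass to subcontinua and get a sequence as above with $\diam f^{k_j}(A_j)=\eps$.

Since $X$ is locally connected, $\Lambda$ is covered by finitely many of these small continua $G_1,\dots,G_s$. For each $n$ the sets $f^n(G_i)$ still cover $\Lambda$, and along a subsequence each of them converges to a point. So $\Lambda$ is finite, a contradiction.
\end{proof}

\begin{definition}
We denote by $u$ the largest integer such that $H^u_c(C\cap V)\neq0$ for some $C\in\cK$ and some open set $V$.
\end{definition}

One has $1\leq u\leq d$. Indeed, if $x\neq y$ belong to a continuum $C$, then $H^1_c(C\setminus\{x,y\})\neq0$ by (C1).

\subsection{Transfer maps}

\begin{definition}
A \emph{block} is a pair $B=(F,V)$ of subsets of $X$, with $F$ compact and $V$ open. We set $H(B)=H^u_c(F\cap V)$.

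A \emph{link of time $n\geq1$} from $B=(F,V)$ to $B'=(F',V')$ is an open and closed subset $P$ of $F\cap f^{-n}(\overline{V'})$ such that
$$P\subset V\quad\text{and}\quad f^n(P)\subset F'.$$
It is \emph{strict} if $f^n(P)$ lies in the interior of $F'$ in $X$. It is \emph{thin} if each set $f^k(P)$, $0\leq k<n$, lies in $U$ and has diameter at most $c$.
\end{definition}

One may think of $F$ as a tube around an unstable set, and of $P$ as a part of this tube whose image runs through $V'$. The set $P\cap f^{-n}(V')$ is open in $F\cap V$, and $f^n$ maps it onto a closed subset of $F'\cap V'$. Pulling back and then extending by zero defines the \emph{transfer map}
$$T_P\colon H(B')\longrightarrow H^u_c\big(P\cap f^{-n}(V')\big)\longrightarrow H(B).$$

\begin{lemma}\label{l.compose}
Let $P$ be a link of time $n$ from $B$ to $B'$, and $P'$ a link of time $n'$ from $B'$ to $B''$.
\begin{enumerate}
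\item The set $P*P'=P\cap f^{-n}(P')$ is a link of time $n+n'$ from $B$ to $B''$, and $T_{P*P'}=T_PT_{P'}$. It is strict (resp.\ thin) if both links are.
\item If $P$ is strict, then $T_PT_{P'}$ has finite rank.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $P*P'$ is a compact subset of $F\cap f^{-n-n'}(\overline{V''})$. Let $y$ be a point of the latter set which is close to $P*P'$. Then $f^n(y)$ is close to $P'$, so it lies in $V'$, and therefore $y\in P$. Hence $f^n(y)\in F'\cap f^{-n'}(\overline{V''})$, and therefore $f^n(y)\in P'$. This shows that $P*P'$ is relatively open. The other conditions are clear, and the formula for the transfer follows from (C1).

For the second item, let $F_0=f^n(P)\subset\Int F'$, and choose an open set $V_0\supset P'$ with $\overline{V_0}\subset V'$. The composition $T_PT_{P'}$ factors through the restriction map
\begin{equation}\label{e.restriction}
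\check H^u(F',F'\setminus V_0)\longrightarrow\check H^u(F_0,F_0\setminus V').
\end{equation}
The first pair is a neighborhood of the second one in $X$. Let $r$ be a retraction from a neighborhood of $X$ in $\RR^d$ onto $X$. There is a pair of compact polyhedra which contains $(F_0,F_0\setminus V')$ and which is mapped by $r$ into $(F',F'\setminus V_0)$. The map~\eqref{e.restriction} factors through the cohomology of this pair, which is finite-dimensional.
\end{proof}

\subsection{The three steps: proof of the main theorem}

The first theorem says that finitely many classes are enough to describe all the classes of degree $u$ on unstable sets.

\begin{theorem}\label{t.models}
There is a finite family $(B_\mu,\alpha_\mu)_{\mu\in\cM}$ of blocks $B_\mu$ and classes $\alpha_\mu\in H(B_\mu)$ with the following property.

Let $C\in\cK$, let $V$ be open, let $\alpha\in H(C,V)$ and $\eta>0$. For every large enough $n$, there are finitely many non-empty strict links $P_e$ of time $n$, from $(C,V)$ to blocks $B_{\mu(e)}$, such that
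$$\alpha=\sum_e T_{P_e}\alpha_{\mu(e)},\qquad \diam P_e<\eta,\qquad \diam f^k(P_e)<\eps\ \text{ for }0\leq k\leq n.$$
\end{theorem}

The second one produces links from a block to itself, away from any prescribed small set.

\begin{theorem}\label{t.loops}
Let $Z\subset\Lambda$ be a closed set, possibly empty, which contains no non-trivial unstable continuum. Then there exist a block $B$, a non-zero linear form $z$ on $H(B)$, and two strict thin links $R_0,R_1$ from $B$ to $B$, with the same time, such that
\begin{itemize}
\item[--] the sets $R_0$, $R_1$ and $Z$ are pairwise disjoint;
\item[--] $z\circ T_{R_0}=z\circ T_{R_1}=z$.
\end{itemize}
\end{theorem}

If $P$ is a strict link from a block to itself, the ranks of the maps $T_P^k$, $k\geq2$, are finite and non-increasing. We call their limit the \emph{stable rank} of $T_P$.

\begin{theorem}\label{t.closing}
Let $P$ be a strict thin link of time $n$ from a block to itself, and assume that $T_P$ has stable rank $\rho\geq1$. Then $P\cap\Lambda$ contains a periodic point of $f^n$ of period at most $\rho$.
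\end{theorem}

\begin{proof}[Proof of the main theorem]
Apply theorem~\ref{t.loops} with $Z=\emptyset$. Let $n$ be the time of the two links, and let $\rho$ be the largest rank of the four maps $T_{R_i}T_{R_j}$. For $s\in\{0,1\}^k$, consider the link $R_s=R_{s_1}*\dots*R_{s_k}$. These $2^k$ sets are pairwise disjoint. Since $z\circ T_{R_s}=z$, the stable rank of $T_{R_s}$ lies between $1$ and $\rho$. By theorem~\ref{t.closing}, each set $R_s\cap\Lambda$ contains a fixed point of $f^{\rho!\,nk}$. This gives the first item with $N=\rho!\,n$.

Now let $Z$ be the closure of the set of periodic points of $\Lambda$. If the second item failed, theorem~\ref{t.loops} would apply to $Z$. By theorem~\ref{t.closing}, the link $R_0$ would contain a periodic point of $\Lambda$. This is impossible since $R_0\cap Z=\emptyset$.
\end{proof}

\subsection{Non-invertible maps: proof of corollary~\ref{c.maps}}

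We use a theorem of Brown~\cite{Bro}: \emph{if a self-map $h$ of a compact metric space $Y$ is a uniform limit of homeomorphisms of $Y$, then the space of full orbits of $h$ is homeomorphic to $Y$.}

Let $g\colon K\to K$ be the given map. Embed $K$ in the interior of a closed cube $I$ centered at $0$ in a torus $\TT^\ell$. Choose an open set $W\supset K$ with $\overline W\subset\Int I$ and a retraction $r\colon\overline W\to K$. Extend $g\circ r$ to a continuous map $\bar g\colon\TT^\ell\to I$. Let $\pi$ be a uniform limit of homeomorphisms of $\TT^\ell$ with $\pi(I)=\{0\}$. The map
$$h(x,y)=(\bar g(x)+\pi(y),\,x)$$
is a uniform limit of homeomorphisms of $\TT^{2\ell}$. By Brown's theorem, its natural extension is a homeomorphism of a torus.

Since $h(\overline W\times I)\subset K\times\overline W\subset W\times\Int I$, the full orbits of $h$ which stay in $W\times\Int I$ form an attractor. They are exactly the sequences $(x_k,x_{k-1})_{k\in\ZZ}$, where $(x_k)$ is a full orbit of $g$. So this attractor is conjugate to the natural extension of $g$, whose periodic points are in bijection with those of $g$, with the same periods. The main theorem concludes the proof. \qed

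\section{Classes of top degree: proof of theorem~\ref{t.models}}\label{s.models}

Let $\delta$ be given by lemma~\ref{l.kato}. Fix a triangulation $\cT$ of a cube of $\RR^d$ containing $X$, such that the closed stars of its vertices have diameter at most $\delta$. For a simplex $\tau$, we denote by $\mathring\tau$ the open simplex and by $S_\tau$ its open star. The set $\mathring\tau$ is closed in $S_\tau$.

\subsection{The models}

We will choose successive subdivisions $\cT_0=\cT,\cT_1,\dots,\cT_{d+1}$. For a compact set $C$, let $[C]_j$ be the smallest subcomplex of $\cT_j$ containing $C$. It is the union of the simplices $\theta$ of $\cT_j$ such that $\mathring\theta$ meets $C$. One has $[C]_{j+1}\subset[C]_j$.

\begin{lemma}\label{l.extension}
The subdivisions can be chosen so that the following holds for all $0\leq j\leq d$, $C\in\cK$ and $\tau\in\cT$. For each class $\gamma\in H^u_c([C]_j\cap\mathring\tau)$, there is a class in $H^u_c([C]_{j+1}\cap S_\tau)$ which agrees with $\gamma$ on $[C]_{j+1}\cap\mathring\tau$.
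\end{lemma}
\begin{proof}
Assume that $\cT_j$ is chosen. Fix $\tau$ and a subcomplex $Q$ of $\cT_j$, and consider the open set $W=S_\tau\setminus\mathring\tau$. The space $H^{u+1}_c(Q\cap W)$ is the cohomology of a pair of finite complexes, so it is finite.

If $C\in\cK$ is contained in $Q$, then $H^{u+1}_c(C\cap W)=0$ by the definition of $u$. By (C2), the restriction map
$$H^{u+1}_c(Q\cap W)\longrightarrow H^{u+1}_c(Q'\cap W)$$
vanishes for every compact set $Q'\subset Q$ contained in a small neighborhood of $C$. The elements of $\cK$ contained in $Q$ form a compact family, and there are finitely many pairs $(\tau,Q)$. So the size of this neighborhood can be taken independent of $\tau$, $Q$ and $C$.

Choose $\cT_{j+1}$ with a mesh smaller than this size. The restriction above then vanishes for $Q=[C]_j$ and $Q'=[C]_{j+1}$. The lemma follows from the exact sequence
$$H^u_c(Q'\cap S_\tau)\to H^u_c(Q'\cap\mathring\tau)\to H^{u+1}_c(Q'\cap W)$$
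and its naturality for the inclusion $Q'\subset Q$.
\end{proof}

Let $\cM$ be the finite set of triples $\mu=(\tau,Q,a)$, where $\tau\in\cT$, $Q$ is a subcomplex of $\cT_{d+1}$ and $a\in H^u_c(Q\cap S_\tau)$. By (C2), the class $a$ extends to $Q^+\cap S_\tau$ for some compact neighborhood $Q^+$ of $Q$ in the cube. We fix such an extension, set
$$B_\mu=(F_\mu,V_\mu)=(Q^+\cap X,\;S_\tau\cap X),$$
and let $\alpha_\mu\in H(B_\mu)$ be the restriction of this extension.

\subsection{Sheets of an iterated unstable set}

Let $C,V,\alpha,\eta$ be as in the theorem. By (C2), $\alpha$ is extended from a class $\alpha'\in H(C,V')$ with $\overline{V'}\subset V$. We reduce $\eta$ so that any subset of $X$ of diameter less than $\eta$ which meets $V'$ lies in $V$, and so that (C3) applies to $\alpha'$ for covers of mesh less than $\eta$. Take $n\geq m(\eta)$ and set $Y=f^n(C)$.

\paragraph{The sheets.}
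Let $v$ be a vertex of $\cT$ and let $A$ be a component of $Y\cap\overline{S_v}$. One has $\diam A\leq\delta$. Moreover $A$ is unstable, since $f^{-n}(A)\subset C$. The second item of lemma~\ref{l.kato} gives $\diam f^{-k}(A)<\eps$ for all $k\geq0$. The first item then gives $\diam f^{-n}(A)<\eta$.

A component of a compact set has arbitrarily small open and closed neighborhoods. Hence $Y\cap\overline{S_v}$ has a finite partition into compact sets $G$, which we call the \emph{sheets over $v$}, such that
\begin{equation}\label{e.sheets}
\diam f^{-k}(G)<\eps\ \text{ for }0\leq k\leq n,\qquad\diam f^{-n}(G)<\eta.
\end{equation}
Since $f^{-n}(G)\subset C$, every sheet belongs to $\cK$.

\paragraph{The nerve.}
The sets $G\cap S_v$, indexed by the pairs $(v,G)$, form an open cover of $Y$. Let $\cN$ be its nerve. The sheets over a given vertex are disjoint, so the simplicial map $p\colon\cN\to\cT$ defined by $p(v,G)=v$ is injective on each simplex. In particular $\dim\cN\leq d$.

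The barycentric coordinates of $\cT$ give a partition of unity subordinate to this cover. The associated map $\iota\colon Y\to\cN$ satisfies $p\circ\iota=\mathrm{id}$, and we use it to regard $Y$ as a subset of $\cN$. For a simplex $\sigma$ of $\cN$, let $\St\sigma$ be its open star, and let $G_\sigma\in\cK$ be the intersection of the sheets at its vertices. Then
$$Y\cap\St\sigma=G_\sigma\cap S_{p(\sigma)}.$$
Pull the subdivision $\cT_j$ back to $\cN$, and let $Y_j$ be the smallest subcomplex of the resulting subdivision which contains $Y$.

\begin{lemma}\label{l.nerve}
Let $\sigma$ be a simplex of $\cN$ and $\tau=p(\sigma)$. For each $j$, the map $p$ induces a proper map $Y_j\cap\St\sigma\to[G_\sigma]_j\cap S_\tau$ and a homeomorphism $Y_j\cap\mathring\sigma\to[G_\sigma]_j\cap\mathring\tau$.
\end{lemma}
\begin{proof}
Since $p$ is injective on simplices, $\St\sigma=\overline{\St\sigma}\cap p^{-1}(S_\tau)$. So $p\colon\St\sigma\to S_\tau$ is proper. A point of $Y_j\cap\St\sigma$ belongs to a simplex $\theta$ of the subdivision such that $\mathring\theta$ meets $Y$. The open simplex $\mathring\theta$ lies in $\St\sigma$, hence it meets $G_\sigma$, and $p(\theta)\subset[G_\sigma]_j$. This gives the first map.

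The second map is an embedding, and it remains to see that it is onto. A point $x\in[G_\sigma]_j\cap\mathring\tau$ belongs to a simplex $\theta'$ of $\cT_j$ whose interior contains a point $y\in G_\sigma$. Then $y\in S_\tau$, so $y$ lies in the interior of a simplex of $\cN$ containing $\sigma$. The lift of $\theta'$ to this simplex is contained in $Y_j$, and it contains the point of $\mathring\sigma$ above $x$.
\end{proof}

\subsection{Induction on the skeleta}

Let $\cN_0$ be the subcomplex of the simplices $\sigma$ such that $Y\cap\St\sigma$ is not contained in $f^n(V')$. Let $\Omega_j$ be the union of the open simplices of $\cN$ which have dimension at least $j$ and do not belong to $\cN_0$. These sets are open in $\cN$, with $\Omega_0=\cN\setminus\cN_0$ and $\Omega_{d+1}=\emptyset$.

By (C3) and~\eqref{e.sheets}, there is a class $\beta_0\in H^u_c(Y_0\cap\Omega_0)$ whose restriction to $Y\cap\Omega_0$, extended by zero to $Y\cap f^n(V')$, is equal to $(f^{-n})^*\alpha'$.

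Suppose that $\beta_j\in H^u_c(Y_j\cap\Omega_j)$ has been defined for some $j\leq d$. The set $\Omega_j\setminus\Omega_{j+1}$ is closed in $\Omega_j$, and it is the disjoint union of the open $j$-simplices $\mathring\sigma$ with $\sigma\notin\cN_0$. For such a simplex, lemma~\ref{l.nerve} identifies the restriction of $\beta_j$ to $Y_j\cap\mathring\sigma$ with a class on $[G_\sigma]_j\cap p(\mathring\sigma)$. Lemma~\ref{l.extension} then provides a class
$$a_\sigma\in H^u_c\big([G_\sigma]_{j+1}\cap S_{p(\sigma)}\big)$$
such that $p^*a_\sigma\in H^u_c(Y_{j+1}\cap\St\sigma)$ agrees with $\beta_j$ on $Y_{j+1}\cap\mathring\sigma$.

The star $\St\sigma$ is contained in $\Omega_j$ and meets $\Omega_j\setminus\Omega_{j+1}$ exactly in $\mathring\sigma$. By exactness there is $\beta_{j+1}\in H^u_c(Y_{j+1}\cap\Omega_{j+1})$ such that
$$\beta_j=\beta_{j+1}+\sum_{\dim\sigma=j,\ \sigma\notin\cN_0}p^*a_\sigma\qquad\text{in }H^u_c(Y_{j+1}\cap\Omega_j),$$
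where restrictions and extensions by zero are understood. The induction ends with $\beta_{d+1}=0$. Restricting these identities to $Y$ and adding them, we obtain
\begin{equation}\label{e.sum}
(f^{-n})^*\alpha'=\sum_{\sigma\notin\cN_0}a_\sigma|_{G_\sigma\cap S_{p(\sigma)}}\qquad\text{in }H^u_c(Y\cap f^n(V')).
\end{equation}

For $\sigma\notin\cN_0$, let $\mu(\sigma)\in\cM$ be the triple formed by $p(\sigma)$, by $[G_\sigma]_{d+1}$ and by the restriction of $a_\sigma$. Define
$$P_\sigma=f^{-n}\big(G_\sigma\cap\overline{V_{\mu(\sigma)}}\big).$$
This set is open and closed in $C\cap f^{-n}(\overline{V_{\mu(\sigma)}})$, because $\overline{V_{\mu(\sigma)}}\subset\overline{S_v}$ for each vertex $v$ of $p(\sigma)$. It satisfies the required diameter bounds by~\eqref{e.sheets}. It meets $V'$, so it is contained in $V$. Its image by $f^n$ lies in $[G_\sigma]_{d+1}\cap X\subset\Int F_{\mu(\sigma)}$. Thus $P_\sigma$ is a non-empty strict link from $(C,V)$ to $B_{\mu(\sigma)}$, and~\eqref{e.sum} says that $\alpha=\sum_\sigma T_{P_\sigma}\alpha_{\mu(\sigma)}$. \qed

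\section{A finite graph of blocks: proof of theorem~\ref{t.loops}}\label{s.loops}

\subsection{Tubes}

Fix a finite $\eps$-dense set $\cA\subset\Lambda$ and a strictly increasing sequence $(r_k)_{k\geq0}$ in $[3\eps,4\eps]$. To a finite or infinite word $w=(w_0,w_1,\dots)$ in the alphabet $\cA$ we associate the compact set
$$F_w=\{y\in X:\ d(f^{-k}(y),w_k)\leq r_k\text{ for every index }k\text{ of }w\}.$$
If $w$ is infinite, the backward iterates of $F_w$ lie in $U$ and have diameter at most $8\eps\leq c$. So $F_w$ is empty or belongs to $\cK$. For $\mu\in\cM$ we set
$$B_{\mu,w}=(F_\mu\cap F_w,\;V_\mu),$$
and we denote by $\alpha_{\mu,w}\in H(B_{\mu,w})$ the restriction of $\alpha_\mu$.

\begin{lemma}\label{l.graph}
There exist $L\geq1$ and a finite set $\cE$ of strict thin links between the blocks $B_{\mu,w}$ with $w$ of length $L$, all disjoint from $Z$, with the following property.

Let $z$ be a linear form on $H(B_{\mu,w})$ with $z(\alpha_{\mu,w})\neq0$. Then $\cE$ contains two disjoint links $P_0,P_1$, from $B_{\mu,w}$ to blocks $B_{\mu_0,w^0}$ and $B_{\mu_1,w^1}$, such that $z(T_{P_i}\alpha_{\mu_i,w^i})\neq0$ for $i=0,1$.
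\end{lemma}
\begin{proof}
Fix $\mu\in\cM$ and an infinite word $\omega$. We will build the links starting at $B_{\mu,w}$ for all the finite words $w$ which begin with a long enough prefix of $\omega$. Their targets will be indexed by words of the same length as $w$. The lemma then follows from the compactness of $\cA^{\NN}$.

Set $C=F_\mu\cap F_\omega$, $V=V_\mu$ and $\alpha=\alpha_{\mu,\omega}$. If $C$ is empty, then $H(B_{\mu,w})=0$ as soon as the prefix is long, and no link is needed. So we assume that $C\in\cK$.

\smallskip\noindent
\emph{Step 1: several decompositions of $\alpha$.}
The set $C\cap Z$ is totally disconnected, since every continuum in $C$ is unstable. For $x\in C$, the class $\alpha$ therefore vanishes on $C\cap V\cap(Z\cup\{x\})$, because $u\geq1$. By (C2) it vanishes on $C\cap V\cap(Z\cup D)$ for a small closed ball $D$ centered at $x$. Choose finitely many of these balls $D_1,\dots,D_s$ whose interiors cover $C$. Choose $\eta>0$ so that any set of diameter less than $\eta$ which meets $C$ is contained in one of them.

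By (C1), for each $i$ the class $\alpha$ is extended from $C\cap V\setminus(Z\cup D_i)$. Theorem~\ref{t.models} gives a time $n$ and decompositions
\begin{equation}\label{e.decompositions}
\alpha=\sum_{e\in E_i}T_{P_e}\alpha_{\mu(e)},\qquad i=1,\dots,s,
\end{equation}
where the links $P_e$ with $e\in E_i$ are contained in $V\setminus(Z\cup D_i)$.

\smallskip\noindent
\emph{Step 2: passing to finite words.}
For $e\in E_i$, choose an open neighborhood $O_e$ of $P_e$ in $X$, and letters $a_0,\dots,a_n\in\cA$ depending on $e$, such that:
\begin{itemize}
\item[--] $\overline{O_e}\cap C\cap f^{-n}(\overline{V_{\mu(e)}})=P_e$;
\item[--] $\overline{O_e}\subset V\setminus(Z\cup D_i)$, \ $\diam\overline{O_e}<\eta$ \ and \ $f^n(\overline{O_e})\subset\Int F_{\mu(e)}$;
\item[--] $f^k(\overline{O_e})$ lies in the open ball of radius $3\eps$ centered at $a_k$, for $0\leq k\leq n$.
\end{itemize}
If $w$ begins with a long prefix of $\omega$, the compact set $F_\mu\cap F_w\cap f^{-n}(\overline{V_{\mu(e)}})$ misses the boundary of $O_e$. Its intersection $P^w_e$ with $O_e$ is then open and closed in it.

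Let $w'$ be the word $(a_n,\dots,a_1,w_0,w_1,\dots)$, truncated to the length of $w$. For $y\in f^n(P^w_e)$, the distance $d(f^{-k}(y),w'_k)$ is less than $3\eps\leq r_k$ when $k<n$, and at most $r_{k-n}<r_k$ when $k\geq n$. So $y\in\Int F_{w'}$. Therefore $P^w_e$ is a strict thin link from $B_{\mu,w}$ to $B_{\mu(e),w'}$, disjoint from $Z$.

The classes $T_{P^w_e}\alpha_{\mu(e),w'}$ are compatible with restriction when $w$ is lengthened, and for prefixes $w$ of $\omega$ they restrict to $T_{P_e}\alpha_{\mu(e)}$ on $C$. By (C2) and~\eqref{e.decompositions}, if $w$ begins with a long enough prefix of $\omega$, then
\begin{equation}\label{e.finite}
\alpha_{\mu,w}=\sum_{e\in E_i}T_{P^w_e}\alpha_{\mu(e),w'},\qquad i=1,\dots,s.
\end{equation}

\smallskip\noindent
\emph{Step 3: two disjoint links.}
Assume that $z(\alpha_{\mu,w})\neq0$. Each of the sums~\eqref{e.finite} has a term on which $z$ does not vanish. Take such a term $e\in E_1$. The set $\overline{O_e}$ is contained in some ball $D_i$. Take such a term $e'\in E_i$. The link $P^w_{e'}$ avoids $D_i$, so it is disjoint from $P^w_e$.
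\end{proof}

\subsection{Finding the loops}

A \emph{state} is a triple $(\mu,w,z)$, where $w$ has length $L$ and $z$ is a linear form on $H(B_{\mu,w})$ with $z(\alpha_{\mu,w})\neq0$.

States exist. Indeed, by the definition of $u$, some space $H(C,V)$ with $C\in\cK$ contains a non-zero class. Apply theorem~\ref{t.models} to it with $n\geq L$. One of the terms $T_P\alpha_\mu$ is non-zero, so $\alpha_\mu$ has a non-zero restriction to $f^n(P)\cap V_\mu$. The diameter bounds show that $f^n(P)\subset F_\mu\cap F_w$ for some word $w$ of length $L$. Hence $\alpha_{\mu,w}\neq0$.

Lemma~\ref{l.graph} gives two arrows leaving each state $(\mu,w,z)$. They are labeled by disjoint links $P_0,P_1$ and lead to the states $(\mu_i,w^i,z\circ T_{P_i})$.

From a given state only finitely many states can be reached. Indeed, after a path whose last two labels are $P$ and $P'$, the linear form vanishes on the kernel of $T_PT_{P'}$. This kernel has finite codimension by lemma~\ref{l.compose}. Since the field and the set $\cE$ are finite, there are finitely many such forms.

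A finite directed graph has a strongly connected component which no arrow leaves. Let $(\mu,w,z)$ be a state in such a component and set $B=B_{\mu,w}$. Both arrows leaving this state extend to closed paths. Composing the labels along them, we get strict thin links $R_0\subset P_0$ and $R_1\subset P_1$ from $B$ to $B$, with $z\circ T_{R_i}=z$. They are disjoint from each other and from $Z$. Replacing each of them by a suitable power makes their times equal. \qed

\section{Closing without uniqueness: proof of theorem~\ref{t.closing}}\label{s.closing}

Let $B=(F,V)$ be the block. We write $g=f^n$ and $T=T_P$, and we denote by $P^j=\bigcap_{0\leq k<j}g^{-k}(P)$ the composition of $j$ copies of $P$. Consider the compact $g$-invariant set
$$\Gamma=\bigcap_{k\in\ZZ}g^{-k}(P).$$
Since $P$ is thin, all the iterates of $\Gamma$ by $f$ lie in $U$ and have diameter at most $c$. So $\Gamma$ is contained in $\Lambda$ and is totally disconnected.

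\subsection{Shrinking the block}

\begin{lemma}\label{l.shrink}
For any neighborhood $O$ of $\Gamma$, there is a block $\widetilde B=(\widetilde F,\widetilde V)$ with $\widetilde F\cap\overline{\widetilde V}\subset O$ such that $\widetilde P=\widetilde F\cap g^{-1}(\overline{\widetilde V})$ is a strict link from $\widetilde B$ to itself, whose transfer map $\widetilde T$ has stable rank $\rho$.
\end{lemma}
\begin{proof}
Since $P$ is a strict link, it has a compact neighborhood $N$ such that
$$N\subset V,\qquad g(N)\subset F,\qquad N\cap F\cap g^{-1}(\overline V)=P.$$
Consequently
\begin{equation}\label{e.isolating}
g(N)\cap N\cap g^{-1}(N)\subset P,
\end{equation}
and $\bigcap_{k\in\ZZ}g^k(N)=\Gamma$. Choose $m\geq1$ with $\bigcap_{|k|\leq m}g^k(N)\subset O$. Choose compact sets $N_0,\dots,N_m\subset N$ such that $P\subset\Int N_0$ and $N_{k-1}\subset\Int N_k$. Define
$$\widetilde F=\bigcap_{k=0}^mg^k(N_k),\qquad\widetilde V=\bigcap_{k=0}^mg^{-k}(\Int N_k).$$
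Then $\widetilde F\subset F$, \ $\overline{\widetilde V}\subset V$ \ and \ $\widetilde F\cap\overline{\widetilde V}\subset O$.

A point $y\in\widetilde P$ satisfies $g^{-k}(y)\in N_k$ and $g^{k+1}(y)\in N_k$ for $0\leq k\leq m$. By~\eqref{e.isolating}, both $y$ and $g(y)$ belong to $P\subset\Int N_0$. Using $N_{k-1}\subset\Int N_k$, we get $y\in\widetilde V$ and $g(y)\in\Int\widetilde F$. So $\widetilde P$ is a strict link, and $\widetilde P\subset P$.

To compare the two transfer maps, set $j=m+1$ and
$$A=P^j\cap g^{-j}(\overline{\widetilde V}),\qquad A'=\widetilde F\cap P^j.$$
One has $g^j(A)\subset\widetilde F$ and $A'\subset\widetilde V$. Thus $A$ is a link from $B$ to $\widetilde B$ and $A'$ is a link from $\widetilde B$ to $B$, both of time $jn$. Their compositions are
$$A*A'=P^{2j},\qquad A'*A=\widetilde F\cap P^{2j}\cap g^{-2j}(\overline{\widetilde V})=\widetilde P^{2j}.$$
For the last equality, one inclusion comes from $\widetilde P\subset P$. The other one comes from $g(\widetilde F)\cap P\subset\widetilde F$ and $P\cap g^{-1}(\overline{\widetilde V})\subset\widetilde V$.

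Hence $T^{2j}=T_AT_{A'}$ and $\widetilde T^{2j}=T_{A'}T_A$. For each $k\geq1$ this gives $\rank\widetilde T^{2j(k+1)}\leq\rank T^{2jk}$, and the same inequality with $T$ and $\widetilde T$ exchanged. The stable ranks are therefore equal.
\end{proof}

\subsection{Short cycles}

Assume by contradiction that $\Gamma$ contains no periodic point of $g$ of period at most $\rho$. By compactness, for small $\eta$ it contains no periodic $\eta$-pseudo-orbit of length at most $\rho$ either. Since $\Gamma$ is totally disconnected, it has a finite partition into compact sets $\Gamma_a$ of diameter less than $\eta$. Write $a\to b$ when $g(\Gamma_a)$ meets $\Gamma_b$. This directed graph has no closed path of length between $1$ and $\rho$.

Choose pairwise disjoint open sets $O_a\supset\Gamma_a$ such that $g(O_a)$ meets $O_b$ only when $a\to b$. Apply lemma~\ref{l.shrink} to $O=\bigcup_aO_a$. The blocks $\widetilde B_a=(\widetilde F,\widetilde V\cap O_a)$ satisfy
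$$H(\widetilde B)=\bigoplus_aH(\widetilde B_a).$$
Both $\widetilde P$ and $g(\widetilde P)$ lie in $\widetilde F\cap\overline{\widetilde V}\subset O$. So the sets $\widetilde P_{ab}=\widetilde P\cap O_a\cap g^{-1}(O_b)$ form a partition of $\widetilde P$ into open and closed subsets. Each $\widetilde P_{ab}$ is a strict link from $\widetilde B_a$ to $\widetilde B_b$. The corresponding transfer maps $T_{ab}$ are the entries of $\widetilde T$ for the direct sum above, and $T_{ab}=0$ unless $a\to b$.

Let $W_a\subset H(\widetilde B_a)$ be the sum of the images of the maps $T_{ab}T_{bb'}$, over all $b$ and $b'$. By lemma~\ref{l.compose}, the space $W=\bigoplus_aW_a$ is finite-dimensional. It is invariant by $\widetilde T$ and contains the image of $\widetilde T^2$. So the restriction $\widetilde T|_W$ has stable rank $\rho$, which means that the polynomial
$$\det\big(\mathrm{Id}-t\,\widetilde T|_W\big)$$
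has degree exactly $\rho$.

Write the matrix of $\widetilde T|_W$ in a basis made of bases of the spaces $W_a$. The coefficient of $t^\rho$ is the sum of the principal minors of size $\rho$. A non-zero term in the expansion of such a minor corresponds to a permutation of $\rho$ basis vectors. Any cycle of this permutation gives a closed path of length at most $\rho$ in our graph. There is no such path, so the coefficient of $t^\rho$ vanishes, which is a contradiction.

Hence $\Gamma\subset P\cap\Lambda$ contains a periodic point of $g$ of period at most $\rho$. This proves theorem~\ref{t.closing} and completes the proof of the main theorem. \qed

\end{document}
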